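\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tot}{Tot}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On \emph{fp} spectra and the telescope conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
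We prove the conjecture of Mahowald and Rezk that every \emph{fp} spectrum satisfies the telescope conjecture, at all primes and heights. We deduce this by showing that the telescope conjecture cannot fail by a finite amount: if the $T(n)$- and $K(n)$-localizations of a spectrum differ, then the map between their homotopy groups, with coefficients in a fixed finite complex, has infinite kernel in some degree. As a corollary, a $T(n)$-local spectrum has finite homotopy groups with coefficients in a type $n$ complex exactly when it lies in the thick subcategory generated by Morava $E$-theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
There are two ways to isolate the part of a spectrum of chromatic height at most $n$. The finite localization $L_n^f$ records the periodic families in its homotopy groups. The $E(n)$-localization $L_n$ records what is visible to formal groups, and it is the one that can be computed. Ravenel's telescope conjecture predicted that they agree. This holds for $n\le 1$, and Burklund--Hahn--Levy--Schlank showed that it fails at every prime for every $n\ge2$ \cite{BHLS}. It remains to say for which spectra the two localizations do agree.

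The theories used in practice to detect periodic families, such as $ko$, $tmf$, $BP\langle h\rangle$, and the connective higher real $K$-theories $eo_h$ of Carrick--Hill \cite{CH}, are \emph{fp} spectra in the sense of Mahowald--Rezk \cite{MR}. A bounded below $p$-complete spectrum $Z$ is \emph{fp} of type $\le h$ if $\pi_*(Z\otimes V)$ is a finite group for a finite spectrum $V$ of type $h+1$. Such an $h$ exists exactly when $H^*(Z;\F_p)$ is finitely presented over the Steenrod algebra. In 1999, Mahowald and Rezk conjectured that the telescope conjecture holds for all of these spectra \cite[Conjecture 7.3]{MR}. We prove their conjecture.

\begin{theorem}\label{thm:introMR}
Let $Z$ be an fp spectrum at any prime. For all $n\ge0$, the maps
\[L_n^fZ\to L_nZ\qquad\text{and}\qquad L_{T(n)}Z\to L_{K(n)}Z\]
are equivalences.
\end{theorem}

Above height $1$, the conjecture had been checked on examples. Carrick--Hill prove it for the $eo_h$'s using equivariant orientations \cite[Section 7]{CH}, and Angelini-Knoll proves it for the algebraic $K$-theory of $BP\langle h\rangle$ \cite{AK}. The general case would have followed from the Hahn--Wilson conjecture that $BP\langle h\rangle$ generates the \emph{fp} spectra of type $\le h$ as a thick subcategory. Lee--Pstr\k{a}gowski prove that conjecture at height $1$ and $K(h)$-locally \cite{LP}, but a recent preprint gives counterexamples at height $2$ \cite{OAI}.

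As Lee--Pstr\k{a}gowski point out, the counterexamples of \cite{BHLS} only narrowly miss being \emph{fp}: their homotopy with suitable finite coefficients is bounded, though not finite. Our main technical result shows that this infinitude is forced.

\begin{theorem}\label{thm:introkernel}
For each prime $p$ and each $n\ge1$, there is a finite spectrum $P$ of type $n$ with the following property. If $Z$ is any spectrum such that
\[\pi_iL_n^f(Z\otimes P)\to\pi_iL_n(Z\otimes P)\]
has finite kernel for every $i$, then $L_{T(n)}Z\to L_{K(n)}Z$ is an equivalence.
\end{theorem}

Nothing is assumed about the cokernel. Combined with the $K(n)$-local classification of \cite{LP}, this proves the Hahn--Wilson conjecture in each telescopic layer.

\begin{theorem}\label{thm:introthick}
Let $Z$ be $T(n)$-local, with $n\ge1$, and let $V$ be a finite spectrum of type $n$. The groups $\pi_i(Z\otimes V)$ are all finite if and only if $Z$ lies in the thick subcategory generated by Morava $E$-theory $E_n$. In particular, the $T(n)$-localization of an fp spectrum of type exactly $n$ is a nonzero object of this subcategory.
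\end{theorem}

Applied instead to the sphere, Theorem \ref{thm:introkernel} turns the failure of the telescope conjecture into a statement about homotopy groups. Consequences of this kind were announced in \cite{BHLS}.

\begin{corollary}\label{cor:introinfinite}
For every prime and every $n\ge2$, every finite spectrum of type $n$ has an infinite $v_n$-periodic homotopy group. For $P$ as in Theorem \ref{thm:introkernel}, the map $\pi_iL_n^fP\to\pi_iL_nP$ has infinite kernel for some $i$.
\end{corollary}

\subsection{Notation and conventions}\label{sec:conventions}
\begin{enumerate}
\item Everything is $p$-local, $H_*$ is mod $p$ homology, and $\cA_*$ is the dual Steenrod algebra. We fix $n\ge1$ and set $q=p^n$ and $d=n^2$. We use the thick subcategory and periodicity theorems \cite{HS} without comment.
\item A thick ideal is a thick subcategory of spectra closed under tensoring with arbitrary spectra. We use that $L_n$ and $L_n^f$ are smashing, that $L_n\Sph$ lies in the thick ideal generated by $MU$, and that $L_n^f\Sph\to L_n\Sph$ is an $MU$-equivalence \cite[Chapters 7 and 8]{orange}. We write $C$ for the fiber of $\Sph\to L_n\Sph$, so that $C\otimes C\simeq C$.
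\item We fix a generalized Moore spectrum $F$ of type $n$ that is an $\E_2$-ring. These exist by a theorem of Burklund \cite{burklund}. We set $T:=L_n^fF$. Every $T$-module is $T(n)$-local and killed by a power of $p$. The map $L_{T(n)}Z\to L_{K(n)}Z$ is an equivalence if and only if $C\otimes Z\otimes T=0$.
\item When a finite group acts on a $T$-module, the norm map is an equivalence, by Kuhn's Tate vanishing theorem \cite{kuhn}. In particular, these homotopy fixed points commute with colimits.
\end{enumerate}

\section{Outline of results and methods}

\subsection{A Galois tower over a telescope}
The $K(n)$-local sphere is recovered from $E_n$ by descent along the extended Morava stabilizer group $\G_n$. In Section \ref{sec:galois}, we construct Galois extensions $R_U$ of the telescope $T$, indexed by the open normal subgroups $U\subset\G_n$, and we show that their union $R$ is $E(n)$-local. Abelian Galois extensions were lifted to the $T(n)$-local sphere by Carmeli--Schlank--Yanovski \cite{CSY}, and a lifting theorem for all finite Galois extensions has been announced by Burklund--Clausen--Levy. We prove directly the weak form that we need.

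Both steps rest on one connective statement about Ravenel's spectra $X(M)$. Modulo $(p,\ldots,v_{n-1})$, the homotopy of $X(M)$ contains $n$ more of the classes $v_i$ than its connectivity over $MU$ provides. We prove this in Section \ref{sec:classes}, using the action of a triple loop space on the Thom spectrum $y(n)$ that was studied by Mahowald--Ravenel--Shick \cite{MRS}. In Section \ref{sec:descent}, we combine it with Jeff Smith's idempotents to obtain descent along $X(M)$ for telescopes.

\subsection{Koszul relations}
With the tower in hand, the telescope conjecture becomes a question of hyperdescent, as in \cite{BHLS}. The main new idea is a counting argument which shows that finiteness forces hyperdescent.

Choose a small open subgroup $G\subset\G_n$, with congruence subgroups $G_k$. Let $G$ act on $R_{G_k}$ through $G/G_k$, and form the continuous homotopy fixed points $Y_k:=R_{G_k}^{hG}$. These have an $E(n)$-local colimit. In Section \ref{sec:counting}, we find Euler classes $c_1,\ldots,c_d\in\pi_{-2}Y_k$ which vanish in $L_nY_k$, and we prove that
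\begin{equation}\label{eq:koszul}
Y_k/(c_1,\ldots,c_d)\ \text{ is a sum of $2^d$ shifts of $Y_{k+1}$.}
\end{equation}
The left hand side is built from $2^d$ shifts of $Y_k$. It follows that the kernel of $\pi_*(Z\otimes Y_k)\to\pi_*L_n(Z\otimes Y_k)$ can only shrink in size as $k$ grows. If its size is finite, it is eventually constant, and from then on the $c_i$'s act by zero. No class can then die on the way to the colimit.

\subsection{Questions}
\begin{enumerate}
\item Does every \emph{fp} spectrum lie in the thick ideal generated by $MU$? By Theorem \ref{thm:introMR}, this holds after applying any $L_n^f$.
\item Carrick--Hill use the $eo_h$'s to show that Levy's Euler characteristic $\chi_{BP\langle h\rangle}$ is divisible by the orders of the cyclic $2$-subgroups of the Morava stabilizer group \cite{CH}. Can Theorem \ref{thm:introthick} be used to determine all of the divisibility that \emph{fp} spectra can detect?
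\end{enumerate}

\section{Periodic classes on $X(M)$}\label{sec:classes}
Let $X(M)$ be the Thom spectrum of $\Omega SU(M)\to BU$. It is an $\E_2$-ring with homology $\F_p[b_1,\ldots,b_{M-1}]$, the map $X(M)\to MU$ is an isomorphism on $\pi_i$ for $i\le 2M-2$, and Quillen's idempotent on $MU$ restricts to a self map of $X(M)$ \cite[Section 6.5]{green}. We regard $BP_*$ as a subring of $MU_*$. For $j$ not of the form $p^i-1$, we choose a polynomial generator $x_j\in MU_{2j}$ that maps to zero in $BP_*$. Up to a unit and a polynomial in lower $b$'s, the Hurewicz image of $x_j$ is $b_j$, and $t_i$ is $b_{p^i-1}$. We recall from \cite[Section 4.3]{green} that
\begin{equation}\label{eq:rightunit}
\eta_R(v_{n+i})\equiv v_nt_i^q-v_n^{p^i}t_i+(\text{a polynomial in }t_1,\ldots,t_{i-1})\mod (p,\ldots,v_{n-1}),
\end{equation}
and that this class is congruent to $v_nt_i^q$ mod $v_n^2$ in $k(n)_*BP$.

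\subsection{The spectra $y(n)$}
For all $k,i\ge1$, there is a $p$-local James--Hopf fibration
\[J_{p^i-1}S^{2k}\to\Omega S^{2k+1}\to\Omega S^{2kp^i+1}.\]
By the Hopkins--Mahowald theorem, $H\F_p$ is the Thom spectrum of a double loop map out of $\Omega^2S^3$. Its restriction to $\Omega J_{q-1}S^2$ is the $\E_1$-ring $y(n)$ of \cite{MRS}. The map $y(n)\to H\F_p$ identifies $H_*y(n)$ with the subalgebra of $\cA_*$ generated by $\tau_0,\ldots,\tau_{n-1},\xi_1,\ldots,\xi_n$, so its fiber is $(2q-2)$-connective. When $p=2$, we write $\tau_i$ for the generator of degree $2^{i+1}-1$ and $\xi_{i+1}$ for its square.

For the rest of this section, we fix $N>n$ and set
\[M:=p^{N+1}-1,\qquad X:=X(M),\qquad B:=y(n)\otimes X.\]
The classes $v_r$ with $r\le N$ lie in $\pi_*X$. Our goal is the following.

\begin{proposition}\label{prop:classes}
For $r\le N+n$, the class $v_r\in\pi_*(y(n)\otimes MU)$ lifts to $\pi_*B$.
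\end{proposition}

We first describe $B$ in terms of $\overline X:=X/p\otimes_XX/v_1\otimes_X\cdots\otimes_XX/v_{n-1}$.

\begin{lemma}\label{lem:splitting}
There is an $X$-linear extension $\overline X\to B$ of the unit, and there are classes $\sigma_i\in\pi_{2p^i-2}B$ for $1\le i\le n$, such that multiplication by the ordered monomials in the $\sigma_i$'s gives an equivalence from a sum of even shifts of $\overline X$ to $B$. In particular, $\pi_iB=0$ for odd $i<2M-2$.
\end{lemma}
\begin{proof}
The map $\pi_*B\to H_*X$ is bijective in degrees less than $2q-2$ and surjective in degree $2q-2$. Hence $p,v_1,\ldots,v_{n-1}$ vanish in $\pi_*B$, and we multiply the resulting maps $X/v_i\to B$. We choose $\sigma_i$ to map to $\xi_i$ under $\pi_*B\to H_*X\to\cA_*$.

It suffices to check the equivalence after applying $H\F_p\otimes_X-$, where the target has homotopy $H_*y(n)\subset\cA_*$. The top cell of $X/v_i$ maps to an indecomposable of degree $2p^i-1$, since $v_i$ is detected by $Q_i$. The class $\sigma_i$ maps to $\xi_i$, up to conjugation. Thus a basis is sent to a basis.
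\end{proof}

\subsection{The action of a triple loop space}
We use the following facts for $k\ge2$; see \cite[Part III]{CLM} and \cite{MRS}. The group ring $\Sph[\Omega^3S^{2k+1}]$ is the free $\E_3$-ring on a class of degree $2k-2$. It is graded by weight, and the summand of weight $w$ is $w(2k-2)$-connective. Iterating the top Dyer--Lashof operation gives homology classes $a_j$ of weight $p^j$ and degree $2kp^j-2$, whose double suspensions in $H_*\Omega S^{2k+1}$ are nonzero. Their suspensions $e_j\in H_*\Omega^2S^{2k+1}$ are indecomposable. Setting $f_j=\beta e_j$, the ring $H_*\Omega J_{p^i-1}S^{2k}$ embeds in $H_*\Omega^2S^{2k+1}$, and it is free over $\F_p[f_1,\ldots,f_i]$ on the square-free monomials in $e_0,\ldots,e_{i-1}$.

Let $J\simeq J_{p^{N-n}-1}S^{2q}$ be the fiber of the James--Hopf map $\Omega S^{2q+1}\to\Omega S^{2p^N+1}$. We have a map of $\E_2$-rings
\[A':=\Sph[\Omega^2J]\to A:=\Sph[\Omega^3S^{2q+1}].\]
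Taking Thom spectra along the fibers of the loop map $\Omega^2S^3\to\Omega^2S^{2q+1}$ gives a local system on $\Omega^2S^{2q+1}$ with fiber $y(n)$. It is an algebra for Day convolution, because left Kan extension along a monoidal functor is monoidal. In other words, $y(n)$ is an $\E_1$-$A$-algebra, and
\[y(n)\otimes_A\Sph\simeq H\F_p,\qquad y(n)\otimes_{A'}\Sph\simeq y(N).\]

For an $A$-module $V$, the spectrum $y(n)\otimes_{A'}V$ is the colimit over $\Omega J$ of a local system pulled back from $\Omega^2S^{2q+1}$. This system is constant on the fiber $\Phi:=\Omega^3S^{2p^N+1}$ of $\Omega J\to\Omega^2S^{2q+1}$. We therefore have a map
\[\mu_V:y(n)\otimes\Sph[\Phi]\otimes V\to y(n)\otimes_{A'}V,\]
which is natural in the $A$-module $V$.

\begin{lemma}\label{lem:detection}
Let $N<r\le N+n$. There is a map of $MU$-algebras $\phi:y(N)\otimes MU\to k(r)$ and a class $a\in\pi_{2p^r-2}(y(n)\otimes\Sph[\Phi])$ such that $\phi(\mu_\Sph(a)\otimes1)\ne0$.
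\end{lemma}
\begin{proof}
We give $k(r)$ the structure of an $\E_1$-$MU$-algebra \cite{angeltveit}. The space $J_{p^N-1}S^2$ has dimension $2p^N-2$, and $k(r)\to H\F_p$ has $(2p^r-2)$-connective fiber. By the universal property of Thom spectra \cite{ACB}, the $\E_1$-map $y(N)\to H\F_p$ lifts to $k(r)$. This defines $\phi$.

The class $a_{r-N}\in H_*\Phi$ lies $2p^{r-N}-2\le 2q-2$ degrees above the bottom of its weight summand. It therefore lifts to a class $a$ in the reduced $y(n)$-homology of $\Phi$. Let $y'$ be the spectrum obtained from $y(N)$ by attaching a cell along $\mu_\Sph(a)$. The mapping cone of $\Phi\to\Omega J$ maps to $\Omega^2S^{2q+1}$, and on colimits this gives a map $y'\to H\F_p$.

Since $H_*y(N)\to\cA_*$ is injective, the new cell carries a homology class. Its image under
\[H_*y'\to\cA_*\cong H_*\Omega^2S^3\to H_*\Omega^2S^{2p^N+1}\]
is, up to sign, the suspension $e_{r-N}$ of $a_{r-N}$. Its image in $\cA_*$ is thus indecomposable, so $Q_r$ is nonzero on the generator of $H^0y'$. Since $Q_r$ vanishes on $H^0k(r)$, the map $y(N)\to k(r)$ does not extend over $y'$.
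\end{proof}

\subsection{A deformation of $y(N)$}
We now replace the augmentation $A'\to\Sph$ with a map to a polynomial ring. Let
\[X[z]:=X\otimes\Sph[z_0]\otimes\cdots\otimes\Sph[z_{N-n-1}],\]
where $z_j$ has weight $p^j$ and degree $2qp^j-2$. This is a graded $\E_2$-ring \cite[Section 4.1]{HW}. The double bar construction of $A$ is $\Sph[\Omega S^{2q+1}]$. Hence, as a graded $\E_2$-ring, $A$ has one $\E_2$-cell in each weight $w\ge1$, of dimension $2qw-2$. We set $L=p^N$ and let $A_L$ be the $\E_2$-ring built from the cells of weight at most $L$.

\begin{lemma}\label{lem:theta}
There is a map of graded $\E_2$-rings $\theta:A_L\to X[z]$ such that the classes $\theta_*a_0,\ldots,\theta_*a_{N-n-1}$ are polynomial generators of $H_*X[z]$ over $H_*X$.
\end{lemma}
\begin{proof}
The weight $w$ part of $X[z]$ is a sum of spectra $\Sigma^{2qw-2\ell}X$ with $1\le \ell\le w$. The obstruction to extending over the cell of weight $w\le L$ thus lies in a sum of groups $\pi_{2\ell-3}X$, which vanish. When $w=p^j$ with $j<N-n$, we may alter the extension by $z_j$. The class $a_j$ is nonzero on this cell, since its double suspension is nonzero. We may therefore arrange that $z_j$ has nonzero coefficient in $\theta_*a_j$. For weight reasons, the remaining terms involve only $z_0,\ldots,z_{j-1}$.
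\end{proof}

The map $A_L\to A$ is an equivalence after applying $\tau:=\tau_{\le 2qL}$. The $\E_2$-cells of $A'$ have dimension less than $2L$, so $A'\to A$ lifts to $A_L$. Composing a lift with $\theta$, we may form the $\E_1$-$X[z]$-algebra
\[\widetilde y:=y(n)\otimes_{A'}X[z].\]
It receives a ring map from $B$. The projection $X[z]\to X$ onto weight zero gives a ring map $\widetilde y\to y(N)\otimes X$.

\begin{lemma}\label{lem:free}
The left $B$-module $\widetilde y$ is free on the ordered monomials in classes $s_1,\ldots,s_{N-n}$, with $0<|s_j|\le 2p^N-2$.
\end{lemma}
\begin{proof}
Consider the ring $H\F_p\otimes_{y(n)}\widetilde y\simeq H\F_p\otimes_{A'}X[z]$. Its homotopy is computed by the multiplicative homotopy orbit spectral sequence, with
\[E^2=H_*\Omega J\otimes H_*X[z].\]
The map $\Omega^2J\to\Omega^3S^{2q+1}$ is $(2p^N-3)$-connected. The generators $e_j$ and $f_j$ of $H_*\Omega J$ are therefore suspensions, and so they are transgressive. The class $e_j$ transgresses to $\pm\theta_*a_j$. The class $f_j$ transgresses to zero, since $H_*X[z]$ is even. By Lemma \ref{lem:theta},
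\[E^\infty=H_*X\otimes\F_p[f_1,\ldots,f_{N-n}].\]

It follows that $\pi_*(H\F_p\otimes_B\widetilde y)$ is the quotient of the abutment by the central classes $b_1,\ldots,b_{M-1}$. It has a basis of ordered monomials in classes detected by the $f_j$'s. Thus $\widetilde y$ has a minimal $B$-cell structure with only even cells. By Lemma \ref{lem:splitting}, the cells of dimension at most $2p^N-2$ are attached trivially, so these classes lift to $s_j\in\pi_*\widetilde y$. The monomials in the $s_j$'s give a map from a free $B$-module to $\widetilde y$. It is an equivalence after applying $H\F_p\otimes_B-$, and hence it is an equivalence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:classes}]
We argue by induction on $r$, and we may assume $r>N$. Let $a$ and $\phi$ be as in Lemma \ref{lem:detection}. The $A'$-module structure on $\tau X[z]$ extends to $A$, by way of $A\to\tau A\simeq\tau A_L$. Since $2p^r-2<2qL$, we obtain a class
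\[w:=\mu_{\tau X[z]}(a\otimes1)\in\pi_{2p^r-2}\big(y(n)\otimes_{A'}\tau X[z]\big)\cong\pi_{2p^r-2}\,\widetilde y.\]
By naturality of $\mu$ for the $A$-linear maps $\tau X[z]\to\tau X\leftarrow\Sph$, the image of $w$ in $\pi_*(y(N)\otimes X)$ is $\mu_\Sph(a)\otimes1$. Hence $w$ has nonzero image under the ring map
\[\widetilde y\to y(N)\otimes MU\xrightarrow{\ \phi\ }k(r).\]
This map kills the $s_j$'s for degree reasons. Expanding $w$ in the basis of Lemma \ref{lem:free}, we see that its constant term $c\in\pi_{2p^r-2}B$ has nonzero image in $\pi_*k(r)$.

By Lemma \ref{lem:splitting}, the ring $\pi_*(y(n)\otimes MU)$ is generated by $MU_*$ and the $\sigma_i$'s. The image of $c$ there must involve $v_r$. Its image in $\pi_*(y(n)\otimes BP)$ is thus a unit multiple of $v_r$ plus a polynomial in the lower $v_i$'s and the $\sigma_i$'s. By induction, some class in $\pi_*B$ maps to $v_r\in\pi_*(y(n)\otimes BP)$. Applying Quillen's idempotent on $X$ to this class gives the required lift.
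\end{proof}

\section{Descent along $X(M)$}\label{sec:descent}
In this section, we show that $T$ lies in the thick ideal generated by $y(n)\otimes X(M)$. We write $H(W;Q_n)$ for the Margolis homology of $H_*W$ with respect to $Q_n$.

\subsection{Spectra with finite Margolis homology}

\begin{lemma}\label{lem:acyclic}
If $W$ is bounded below and of finite type, and $H(W;Q_n)=0$, then $T\otimes W=0$.
\end{lemma}
\begin{proof}
Let $V$ be a strongly type $n$ complex, as in the proof of the periodicity theorem \cite[Chapter 6]{orange}, \cite[Section 4]{HS}. Its Margolis homology vanishes for all of the differentials $Q_i$ and $P^s_t$ ($s<t$) of $\cA(n)$ other than $Q_n$. It has a $v_n$-self map $v$ of degree $e|v_n|$ and Adams filtration at least $e$, for some $e>0$.

These vanishing conditions say that $H^*V$ is free over certain elementary Hopf subalgebras, so they pass to $V\otimes W$. The $Q_n$-homology of $V\otimes W$ vanishes by the K\"unneth formula. By the theorems of Anderson--Davis and Miller--Wilkerson \cite{AD,MW}, the Adams spectral sequence of $V\otimes W$ then has a vanishing line of slope less than $1/|v_n|$. Every class in $\pi_*(V\otimes W)$ is therefore killed by a power of $v$.
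\end{proof}

We need the following theorem of Jeff Smith \cite[Section C.2]{orange}. Let $V$ be a finite dimensional $\Z/2$-graded $\F_p$-vector space. There is an integer $k$ and an idempotent $e\in\Z_{(p)}[\Sigma_k]$ such that $eV^{\otimes k}\ne0$, while $eU^{\otimes k}=0$ for every graded subspace $U\subset V$ whose even part is a proper subspace of that of $V$.

\begin{lemma}\label{lem:smith}
Let $W$ be bounded below and of finite type. If $H(W;Q_n)$ is finite and $K(n)_*W\ne0$, then $T$ lies in the thick ideal generated by $W$.
\end{lemma}
\begin{proof}
After suspending, we may assume that $K(n)_*W$ is nonzero in even degrees. It has finite rank, by the Atiyah--Hirzebruch spectral sequence. Let $V$ be the $D$-skeleton of a minimal cell structure on $W$, and let $U$ be the fiber of $V\to W$. We take $D$ so large that $K(n)_*V\to K(n)_*W$ is onto and $H(W;Q_n)$ vanishes above degree $D$. Then $K(n)_*U$ is a subspace of $K(n)_*V$ with strictly smaller even part. Moreover, $H(W/V;Q_n)$ is concentrated in degrees $D+1,\ldots,D+2q-1$. There is no room for later Atiyah--Hirzebruch differentials, so $H(U;Q_n)$ and $K(n)_*U$ have the same even and odd dimensions.

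Let $e\in\Z_{(p)}[\Sigma_k]$ be Smith's idempotent for the dimensions of $K(n)_*V$. Each page of the Atiyah--Hirzebruch spectral sequence for $K(n)_*V^{\otimes k}$ is, $\Sigma_k$-equivariantly, the $k$-th tensor power of the corresponding page for $V$. The finite spectrum $eV^{\otimes k}$ thus has nonzero $K(n)$-homology. On the other hand,
\[H(eU^{\otimes k};Q_n)=eH(U;Q_n)^{\otimes k}=0,\]
so $T\otimes eU^{\otimes k}=0$ by Lemma \ref{lem:acyclic}.

The cofiber of $U^{\otimes k}\to V^{\otimes k}$ lies in the thick ideal generated by $W$. Hence so does $T\otimes eV^{\otimes k}=L_n^f(F\otimes eV^{\otimes k})$. Since $F\otimes eV^{\otimes k}$ has type $n$, so does $T$.
\end{proof}

\subsection{Descendability}

\begin{proposition}\label{prop:descent}
For every $M$, the spectrum $T$ lies in the thick ideal generated by $y(n)\otimes X(M)$. In particular, tensoring with $y(n)$ or with $X(M)$ is conservative on $T$-modules.
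\end{proposition}
\begin{proof}
We may increase $M$, so we use the notation of Section \ref{sec:classes}. For $1\le i\le N$, Proposition \ref{prop:classes} gives a lift of $v_{n+i}$ to $\pi_*B$. Since $\overline X$ is a retract of $B$, multiplication by this lift gives an $X$-linear self map $g_i$ of $\overline X$, whose base change to $MU$ is multiplication by $v_{n+i}$. Let $W$ be the tensor product over $X$ of the cofibers $\overline X/g_i$ for $1\le i\le N$ and the cofibers $X/x_j$ for $j<M$. It lies in the thick subcategory generated by $B$, so it suffices to check the hypotheses of Lemma \ref{lem:smith}.

All of the elements we have coned off vanish in $K(n)_*$. Thus $K(n)\otimes_XW\ne0$, and so $K(n)_*W\ne0$.

The module $k(n)_*\overline X$ is free over $k(n)_*X$, and it embeds in $k(n)_*(MU\otimes_X\overline X)$. The map $g_i$ therefore acts on it as $\eta_R(v_{n+i})$, which is $v_nt_i^q$ mod $v_n^2$. It follows that $H_*(\overline X/g_i)$, with the differential $Q_n$, is a finite sum of Koszul complexes on $t_i^q$ over $H_*X$. The $x_j$'s form a regular sequence in $H_*X$ with quotient $\F_p[t_1,\ldots,t_N]$. Hence $(H_*W,Q_n)$ is a finite sum of Koszul complexes on $t_1^q,\ldots,t_N^q$ over this quotient, and its homology is finite.
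\end{proof}

\begin{corollary}\label{cor:powers}
Let $S$ be an $\E_2$-ring under $T$, and let $x\in\pi_*L_nS$ have even degree. For some $r$, there is a class in $\pi_*S$ with the same image as $x^{p^r}$ in $MU_*S\cong MU_*L_nS$.
\end{corollary}
\begin{proof}
The image of $x$ in $MU_*S$ is primitive. Since $MU=\colim X(M)$, it comes from a primitive class in $X(M)_*S$ for some $M$. By Proposition \ref{prop:descent}, the $X(M)$-based Adams tower of $S$ is nilpotent. The spectral sequence thus converges, and it has a horizontal vanishing line at a finite page. From $E_2$ on, its pages are graded commutative rings killed by a fixed power of $p$. By the Leibniz rule, the $p^r$-th power of our class is a permanent cycle for large $r$.
\end{proof}

\section{Galois extensions of a telescope}\label{sec:galois}
Let $E_n$ be the Morava $E$-theory of the Honda formal group over $\F_q$. Let $\cX_M$ be the $\E_2$-ring $X(M)\otimes\Sph[u^{\pm1}]$, with $|u|=2$, and write $MUP=\cX_\infty$ for the colimit. By Lubin--Tate theory, $MUP_0(E_n\otimes F)$ is a pro-finite \'etale $\G_n$-Galois extension of $MUP_0T$, compatibly with the coactions \cite{goerss}.

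\subsection{Lifting the extensions}

\begin{proposition}\label{prop:galois}
There is a contravariant functor from finite continuous $\G_n$-sets to $\E_2$-rings under $T$, whose values $R_U$ on $\G_n/U$, for open normal subgroups $U$, have the following properties.
\begin{enumerate}
\item We have $R_{\G_n}\simeq T$, and $R_U\simeq R_{U'}^{h(U/U')}$ for $U'\subset U$.
\item There are natural isomorphisms $MUP_*R_U\cong MUP_*(E_n\otimes F)^U$ of comodule algebras.
\item Each $R_U$ is a retract of $L_n^fP$ for a finite spectrum $P$ of type $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the semi-cosimplicial $\E_2$-rings $S_M^\bullet:=T\otimes\cX_M^{\otimes\bullet+1}$. Let $\mathcal E_M$ be the category of semi-cosimplicial finite \'etale $\pi_0S_M^\bullet$-algebras that are compatible with base change along all coface maps. Such an object amounts to finitely presented data in degrees at most $2$, so $\mathcal E_\infty=\colim_M\mathcal E_M$. The Lubin--Tate extension gives a contravariant functor from finite continuous $\G_n$-sets to $\mathcal E_\infty$.

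Fix $M<\infty$ and an object of $\mathcal E_M$, and write $\cX=\cX_M$. \'Etale extensions of $\pi_0$ lift uniquely and functorially to extensions of $\E_2$-rings \cite[Section 7.5.4]{HA}. We obtain a semi-cosimplicial $\E_2$-ring $\widetilde S^\bullet$ under $S_M^\bullet$, and we let $R'$ be its limit. Compatibility with base change implies that the multiplication maps
\[\cX\otimes\widetilde S^\bullet\to\widetilde S^{1+\bullet}\leftarrow\widetilde S^0\otimes\cX^{\otimes\bullet+1}\]
are equivalences. The right hand term is the cobar resolution of the $\cX$-module $\widetilde S^0$, which is split. The tower $\cX\otimes\Tot_s\widetilde S^\bullet$ is therefore pro-constant with value $\widetilde S^0$.

The spectra $V$ for which $V\otimes\Tot_s\widetilde S^\bullet$ is pro-constant form a thick ideal. By Proposition \ref{prop:descent}, this ideal contains $T$. Since $\Tot_s\widetilde S^\bullet$ is a tower of $T$-modules, it is itself pro-constant. We conclude that
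\begin{equation}\label{eq:basechange}
\cX\otimes R'\simeq\widetilde S^0.
\end{equation}
By (\ref{eq:basechange}) and Proposition \ref{prop:descent}, increasing $M$ changes $R'$ by an equivalence. The construction thus defines a functor on $\mathcal E_\infty$, which takes the unit to $T$. Property (2) follows from (\ref{eq:basechange}). The second part of (1) holds for each $\widetilde S^k$, and so it holds in the limit.

For (3), note that $\cX\otimes R'$ is a retract of a finite sum of copies of $\cX\otimes T$ as an $\cX$-module. Hence $\map(R',V\otimes-)$ preserves sums of $L_n^f$-local spectra whenever $V$ is an $\cX$-module. By Proposition \ref{prop:descent}, it does so for $V=T$ as well. Thus $R'\otimes DF$ is a compact $L_n^f$-local spectrum. The same is then true of $R'\otimes F$ and of its retract $R'$. It follows that $R'$ is a retract of $L_n^fP_0$ for a finite spectrum $P_0$, and we take $P=P_0\otimes F$.
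\end{proof}

\subsection{The union of the tower}

\begin{proposition}\label{prop:union}
The ring $R:=\colim_UR_U$ is $E(n)$-local, and $\pi_*R\cong\pi_*(E_n\otimes F)$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:galois}(2), the Adams--Novikov spectral sequence of $L_nR$ has the same $E_2$-page as that of $E_n\otimes F$, which is concentrated on the zero line. Hence $\pi_*L_nR\cong\pi_*(E_n\otimes F)$. This ring is even, and we choose a $p$-typical orientation of $L_nR$.

Let $S:=R\otimes y(n)$, and let $N$, $M$, and $X$ be as in Section \ref{sec:classes}. We claim that $S\to S\otimes X$ is split injective. Since $p,\ldots,v_{n-1}$ vanish in $\pi_*(y(n)\otimes X)$, the map $\pi_*(L_nR\otimes X)\to\pi_*(L_nS\otimes X)$ factors through
\[\Gamma:=\F_q[u^{\pm1}][b_1,\ldots,b_{M-1}].\]
Let $\Lambda\subset\Gamma$ be the graded subring of elements whose images lift to $\pi_*(S\otimes X)$. Both $\pi_*(L_nR\otimes X)$ and $\pi_*(L_nS\otimes X)$ embed in their $MU$-homology, and they also embed in the groups obtained by replacing $X$ with $MU$. It follows that $\Lambda$ contains
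\begin{enumerate}
\item[(a)] the Hurewicz images of $v_n$ and of the $x_j$'s with $j<M$;
\item[(b)] some $p^r$-th power of each homogeneous element, by Corollary \ref{cor:powers} applied to $R\otimes X$;
\item[(c)] the classes $\eta_R(v_{n+i})$ for $1\le i\le N$, by Proposition \ref{prop:classes}.
\end{enumerate}

We show that $\Lambda=\Gamma$. By (b), $\Lambda$ contains $\F_q$ and $u^{\pm p^r}$ for some $r$. By (a), it contains $u^{q-1}$, so it contains $u^{\pm1}$. Suppose that it contains $b_1,\ldots,b_{j-1}$. If $j$ is not of the form $p^i-1$, then $b_j\in\Lambda$ by (a). If $j=p^i-1$, then (c) and (\ref{eq:rightunit}) give $t_i^q-ct_i\in\Lambda$ for a unit $c$ of $\Lambda$. Raising this to the power $q^s$, we see that $t_i^{q^{s+1}}\in\Lambda$ implies $t_i^{q^s}\in\Lambda$. By (b) and downward induction on $s$, we have $t_i\in\Lambda$, and so $b_j\in\Lambda$.

Choose lifts $b_j'\in\pi_{2j}(S\otimes X)$ of the $b_j$'s. Their ordered monomials define a map $\Psi$ from a free $S$-module to $S\otimes X$. We have $MU\otimes S\simeq MU\otimes L_nS$. After tensoring with $MU$, the class $b_j'$ therefore comes from the $2j$-skeleton of $X$, with leading term the homology class $b_j$. There are finitely many $b_j'$'s, so this already holds after tensoring with some $X(M')$. The skeletal filtration of $X$ now shows that $X(M')\otimes\Psi$ is an equivalence. By Proposition \ref{prop:descent}, so is $\Psi$. This proves the claim.

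Letting $N$ tend to infinity, we find that $\pi_*(C\otimes S)\to\pi_*(C\otimes S\otimes MU)$ is injective. The target vanishes because $S$ is $L_n^f$-local. Thus $C\otimes R\otimes y(n)=0$, and $C\otimes R=0$ by Proposition \ref{prop:descent}.
\end{proof}

\section{Koszul relations and finite kernels}\label{sec:counting}
For a profinite group $H$, an $H$-spectrum will mean a hypercomplete sheaf of spectra on finite continuous $H$-sets. Its underlying spectrum is the stalk, and $(-)^{hH}$ denotes global sections. Spectra with an action of a finite quotient of $H$ give examples, as do their colimits. All of our $H$-spectra are $F$-modules.

We use the following standard facts when $H$ has finite $p$-cohomological dimension; see \cite[Section 4.1]{CM}. There is a strongly convergent spectral sequence $H^s_{\mathrm{cts}}(H;\pi_tV)\Rightarrow\pi_{t-s}V^{hH}$. The functor $(-)^{hH}$ preserves colimits, so it commutes with tensoring with a spectrum. For a closed normal subgroup $K$, the spectrum $V^{hK}$ underlies an $H/K$-spectrum with fixed points $V^{hH}$.

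\subsection{Uniform groups and tori}
By a theorem of Lazard, a uniform pro-$p$ group $K$ of dimension $d$ has $H^*_{\mathrm{cts}}(K;\F_p)$ exterior on the $d$-dimensional space $H^1_{\mathrm{cts}}(K;\F_p)$ \cite[Theorem 5.1.5]{SW}. We need a version of this with coefficients in $F$, in families. For $j\in\{0,1\}$, let $S_j:=\mathbb R/p^j\Z$ and $\T_j:=S_j^d$, with the translation actions of $\Z/p^j$ and $(\Z/p^j)^d$. We write $V^{\T_j}$ for the spectrum of maps from $\T_{j+}$ to $V$.

\begin{lemma}\label{lem:torus}
There is an integer $b\ge2$, depending only on $F$ and $d$, with the following property. Let $H$ be a pro-$p$ group of cohomological dimension at most $2d$, and let $\delta:H\to(\Z/p^b)^d$ be a continuous homomorphism. Let $K\subset H$ be a closed normal subgroup that is uniform of dimension $d$, with $\delta(K)=p^j(\Z/p^b)^d$ for some $j\in\{0,1\}$. Let $H$ act on $\T_j$ through $\delta$.
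\begin{enumerate}
\item For every $F$-module $V$ in $H/K$-spectra, $V^{hH}\simeq(V^{\T_j})^{h(H/K)}$.
\item For every $F$-module $V$ in $H$-spectra, $V^{hH}\to(V^{\T_j})^{hH}$ is split injective.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\Z$-equivariant map $\mathbb R\to S_j$ defines a class in $\pi_0(F\otimes S_{j+})^{h\Z}$. The truncation $\tau_{\le2d}(F\otimes S_{j+})$ has finitely many nonzero homotopy groups, each a finite $p$-group. Its $\Z$-fixed points are therefore the colimit of its $\Z/p^b$-fixed points. We choose $b$ so that, for both values of $j$, the truncated class comes from $\Z/p^b$.

Pull this class back along the $i$-th coordinate $\delta_i$ of $\delta$. By the bound on cohomological dimension, it lifts to $\pi_0(F\otimes S_{j+})^{hH}$. The product of these $d$ classes is an $H$-equivariant $F$-linear map $F^{\T_j}\to F$. Its restriction along $F\to F^{\T_j}$ is the identity on underlying spectra, which proves (2).

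By adjunction, we also have a map $F^{\T_j}\to F^{hK}$ of $H/K$-spectra. After base change along $F\to H\F_p$, it induces a map $H^*(\T_j;\F_p)\to H^*_{\mathrm{cts}}(K;\F_p)$. This sends the square-free monomials in the standard generators to the corresponding monomials in the classes $p^{-j}\delta_i\bmod p$. These classes form a basis of $H^1_{\mathrm{cts}}(K;\F_p)$, so the map is an isomorphism by Lazard's theorem. Both $F$-modules are bounded below, and hence $F^{\T_j}\simeq F^{hK}$. Tensoring over $F$ with $V$ gives $V^{\T_j}\simeq V^{hK}$, and (1) follows.
\end{proof}

\subsection{The Koszul relation}
Let $\lambda$ be the standard complex character of $\Z/p$, so that $S_1=S(\lambda)$. By Proposition \ref{prop:union}, $R$ has a unit of degree $2$ and a Thom class for $\lambda$ over $B\Z/p$. By Tate vanishing, both are defined over some $R_U$. Let $\mathcal O$ be the endomorphism ring of the Honda formal group, and choose $a\ge b$ so large that $G:=1+p^a\mathcal O$ is contained in this $U$.

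The groups $G_k:=1+p^{a+k}\mathcal O$ are uniform of dimension $d$. The quotient $G_k/G_{k+b}\cong(\Z/p^b)^d$ is central in $G/G_{k+b}$. We write $R_k:=R_{G_k}$, so that $R=\colim R_k$ is a $G$-spectrum.

\begin{definition}
We define the $\E_2$-ring $Y_k:=R_k^{hG}$, where $G$ acts on $R_k$ through $G/G_k$.
\end{definition}

Each $Y_k$ receives a ring map from $R_0$. By Lemma \ref{lem:torus} with $H=K=G$, the spectrum $Y_0$ is a sum of $2^d$ shifts of $R_0$. The precise form of (\ref{eq:koszul}) is as follows.

\begin{proposition}\label{prop:koszul}
For each $k\ge0$, there are cofiber sequences of $R_0$-modules
\[\Sigma^{-2}Y^{(i-1)}\xrightarrow{\ c_i\ }Y^{(i-1)}\to Y^{(i)}\qquad(1\le i\le d)\]
with $Y^{(0)}=Y_k$, such that each $c_i$ is nilpotent, each $L_nc_i$ is null, and the spectrum $Y^{(d)}$ is a sum of $2^d$ shifts of $Y_{k+1}$.
\end{proposition}
\begin{proof}
The group $\Delta:=G_k/G_{k+1}\cong(\Z/p)^d$ is central in $G/G_{k+1}$, so $G\times\Delta$ acts on $R_{k+1}$ through the multiplication map. This gives an action of $\Delta$ on $Y_{k+1}$. By Tate vanishing, $(-)^{h\Delta}$ commutes with $(-)^{hG}$, so
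\[Y_{k+1}^{h\Delta}\simeq(R_{k+1}^{h\Delta})^{hG}\simeq Y_k.\]
Let $\lambda_1,\ldots,\lambda_d$ be the coordinate characters of $\Delta$, and define the $Y_k$-modules
\[Y^{(i)}:=\big(Y_{k+1}^{S(\lambda_1)\times\cdots\times S(\lambda_i)}\big)^{h\Delta}.\]
Since $R_0$ orients $\lambda_i$, the Gysin sequence gives the stated cofiber sequences. Here $c_i$ is multiplication by the image in $\pi_{-2}Y_k$ of the Euler class of $\lambda_i$. It is nilpotent because $R_0^{t\Z/p}=0$.

Now consider the group
\[H:=\{(g,g')\in G\times G\mid g^{-1}g'\in G_k\},\]
which has cohomological dimension $2d$. By centrality, $\delta(g,g'):=g^{-1}g'$ defines a homomorphism $H\to G_k/G_{k+b}$. We let $H$ act on $R_{k+1}$ and on $R$ through $g'$, and we compute $R_{k+1}^{hH}$ in two ways using Lemma \ref{lem:torus}(1).

First take $K=G_k\times1$. Then $j=0$, and $g'$ identifies $H/K$ with $G$. We get
\[R_{k+1}^{hH}\simeq Y_{k+1}^{\T_0},\]
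which is a sum of $2^d$ shifts of $Y_{k+1}$. Next take $K=1\times G_{k+1}$. Then $j=1$, and $(g,g')\mapsto(g,g^{-1}g')$ identifies $H/K$ with $G\times\Delta$, acting on $R_{k+1}$ as above. We get
\[R_{k+1}^{hH}\simeq\big(Y_{k+1}^{\T_1}\big)^{h\Delta}=Y^{(d)}.\]

It remains to show that $c_i$ vanishes in $\pi_*L_nY_k$. Consider the ring map
\[Y_k\simeq R_{k+1}^{h(G\times\Delta)}\to R_{k+1}^{hH}\to R^{hH}.\]
It kills $c_i$ by Lemma \ref{lem:torus}(2), since the Euler class of $\lambda_i$ vanishes on $\T_1$. Using the normal subgroup $1\times G_k$ of $H$, we see that this map is obtained by applying $(-)^{hG}$ to $R_k\to R^{hG_k}$. By Proposition \ref{prop:galois}(2), $MUP_*R$ is a $G_k$-Galois extension of $MUP_*R_k$, so it has no higher continuous cohomology. Hence $R_k\to R^{hG_k}$ is an $MU$-equivalence. It follows that $L_nY_k\simeq L_nR^{hH}$, which completes the proof.
\end{proof}

\subsection{Counting kernels}
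We now fix a spectrum $Z$. For an $R_0$-module $Y$, let $\kappa(Y)$ be the sum of the lengths of the kernels of
\[\pi_i(Z\otimes Y)\to\pi_iL_n(Z\otimes Y)\]
for $i=0$ and $i=1$. Since $R_0$ is $2$-periodic, $\kappa$ is invariant under shifts.

\begin{lemma}\label{lem:count}
Let $\Sigma^{-2}Y\xrightarrow{c}Y\to Y'$ be a cofiber sequence of $R_0$-modules such that $L_nc$ is null and $\kappa(Y)$ is finite.
\begin{enumerate}
\item We have $\kappa(Y')\le2\kappa(Y)$.
\item If equality holds, then $\pi_*(Z\otimes Y)\to\pi_*(Z\otimes Y')$ is injective.
\item If $\kappa(Y)=0$, then $\pi_*(C\otimes Z\otimes Y)\to\pi_*(C\otimes Z\otimes Y')$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Pi=\pi_*(Z\otimes Y)$ and $\widehat\Pi=\pi_*L_n(Z\otimes Y)$, and let $K$ be the kernel of $\Pi\to\widehat\Pi$. We use primes for the corresponding groups for $Y'$. Suppressing shifts, we have a map of short exact sequences
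\[\begin{array}{ccccccccc}
0&\to&\Pi/c\Pi&\to&\Pi'&\to&\ker(c|_\Pi)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\widehat\Pi&\to&\widehat\Pi'&\to&\widehat\Pi&\to&0.
\end{array}\]
Since $c\Pi\subset K$, passing to kernels gives an exact sequence $0\to K/c\Pi\to K'\to K$. This proves (1). It also shows that equality forces $c\Pi=0$, which proves (2).

If $K=0$, then $c\Pi=0$ and all three vertical maps are injective. Their cokernels then form a short exact sequence. Up to a shift, its first map is the map in (3).
\end{proof}

\begin{lemma}\label{lem:dies}
Let $w\in\pi_*(C\otimes Z\otimes Y_k)$. For all sufficiently large $l$, every map from $Y_k$ to a sum of shifts of $Y_l$ sends $w$ to zero.
\end{lemma}
\begin{proof}
Since $C\otimes C\simeq C$, there is a finite spectrum $C'$ and a map $g:C'\to C\to\Sph$ such that $w$ is in the image of $g\otimes C\otimes Z\otimes Y_k$. We have $\colim Y_l\simeq R^{hG}$. This is $E(n)$-local, because $C\otimes R^{hG}\simeq(C\otimes R)^{hG}=0$ by Proposition \ref{prop:union}. Hence $C'\to\Sph\to Y_l$ is null for all large $l$. As $Y_l$ is a ring, $g\otimes Y_l$ is null. The claim follows by naturality.
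\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introkernel}]
By Proposition \ref{prop:galois}(3), we may choose $P$ so that $R_0$ is a retract of $L_n^fP$. The hypothesis implies that $\kappa(R_0)$ is finite, and so $\kappa(Y_0)$ is finite. By Proposition \ref{prop:koszul} and Lemma \ref{lem:count}(1), we have
\[2^d\kappa(Y_{k+1})=\kappa(Y^{(d)})\le2\kappa(Y^{(d-1)})\le\cdots\le2^d\kappa(Y_k).\]
The sequence $\kappa(Y_k)$ is therefore constant for $k\ge k_0$, say, and for these $k$ all of the inequalities are equalities.

Iterating the maps $Y_k\to Y^{(d)}$, we obtain a map $\iota_{k,l}$ from $Y_k$ to a sum of shifts of $Y_l$ for each $l>k$. For $k\ge k_0$, this map is injective on $\pi_*(Z\otimes-)$ by Lemma \ref{lem:count}(2). A class in the kernel of $\pi_*(Z\otimes Y_k)\to\pi_*L_n(Z\otimes Y_k)$ lifts to $\pi_*(C\otimes Z\otimes Y_k)$, so by Lemma \ref{lem:dies} it is killed by some $\iota_{k,l}$. Thus $\kappa(Y_k)=0$ for all $k\ge k_0$.

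By Lemma \ref{lem:count}(3), the maps $\iota_{k_0,l}$ are now injective on $\pi_*(C\otimes Z\otimes-)$. Applying Lemma \ref{lem:dies} a second time, we find that $C\otimes Z\otimes Y_{k_0}=0$.

Since the $c_i$'s are nilpotent, each $Y_k$ lies in the thick subcategory generated by $Y_{k+1}$. Hence $C\otimes Z\otimes Y_0=0$, and so $C\otimes Z\otimes R_0=0$. Finally, $T\simeq(R_0)_{h(\G_n/G)}$ by Proposition \ref{prop:galois}(1) and Tate vanishing. We conclude that $C\otimes Z\otimes T=0$.
\end{proof}

\section{Chromatic localizations of \emph{fp} spectra}\label{sec:fp}
An \emph{fp} spectrum of type $h$ usually has infinite $v_n$-periodic homotopy groups when $n<h$. At these heights, it is essential that Theorem \ref{thm:introkernel} asks only for a finite kernel.

\begin{theorem}\label{thm:finitetype}
Let $Z$ be a spectrum and let $h\ge0$. If $\pi_i(L_h^fZ/p)$ is finite for all sufficiently large $i$, then $L_h^fZ\to L_hZ$ is an equivalence.
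\end{theorem}
\begin{proof}
Let $W$ be the fiber. We show by downward induction that $W\otimes V=0$ for every finite spectrum $V$ of type at least $n$, where $1\le n\le h+1$. This holds for $n=h+1$, since $W$ is $L_h^f$-local.

Suppose that $n\le h$ and that the statement holds for $n+1$, so that $W$ is $L_n^f$-local. We have $L_n^fL_hZ\simeq L_nZ$, since $L_hZ$ lies in the thick ideal generated by $MU$. Thus $W$ is also the fiber of $L_n^fZ\to L_nZ$. Let $P$ be the type $n$ spectrum of Theorem \ref{thm:introkernel}. The kernel of $\pi_iL_n^f(Z\otimes P)\to\pi_iL_n(Z\otimes P)$ is the image of the composite
\[\pi_i(W\otimes P)\to\pi_i(L_h^fZ\otimes P)\to\pi_iL_n^f(Z\otimes P).\]
The middle group is finite for large $i$, because $P$ lies in the thick subcategory generated by $\Sph/p$. A $v_n$-self map of $P$ makes the kernel periodic in $i$, so it is finite for all $i$. By Theorem \ref{thm:introkernel}, we have $W\otimes P=0$, which completes the induction.

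In particular, $W/p=0$. Since $W$ is also rationally trivial, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introMR}]
Choose $h\ge n$ such that $Z$ is \emph{fp} of type $\le h$. The map $Z\to L_h^fZ$ is an isomorphism on homotopy groups in all large degrees \cite[Section 8]{MR}, \cite[Theorem 3.1.3]{HW}. The groups $\pi_i(Z/p)$ are finite, since $Z$ is bounded below with cohomology of finite type. By Theorem \ref{thm:finitetype}, the map $L_h^fZ\to L_hZ$ is an equivalence. Applying $L_n^f$ gives $L_n^fZ\simeq L_nZ$, and then applying $L_{T(n)}$ gives $L_{T(n)}Z\simeq L_{K(n)}Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introthick}]
The finiteness of the groups $\pi_i(Z\otimes V)$ is a thick condition on $Z$ which holds for $E_n$. It is also a thick condition on $V$, so it does not depend on the choice of $V$. If it holds, then $Z$ is $K(n)$-local by Theorem \ref{thm:introkernel}. Lee--Pstr\k{a}gowski prove that a $K(n)$-local spectrum satisfying this condition lies in the thick subcategory generated by $E_n$ \cite[Theorem 1.7]{LP}.

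Now let $Z'$ be \emph{fp} of type exactly $n$. The groups $\pi_i(L_{T(n)}Z'\otimes V)$ are periodic, and they agree with the finite groups $\pi_i(Z'\otimes V)$ for large $i$. They do not all vanish, since otherwise $Z'$ would have type less than $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:introinfinite}]
For $n\ge2$, the map $L_{T(n)}\Sph\to L_{K(n)}\Sph$ is not an equivalence \cite[Theorem A]{BHLS}. Theorem \ref{thm:introkernel} with $Z=\Sph$ gives the second statement. The first follows, since every type $n$ spectrum generates $P$ as a thick subcategory.
\end{proof}

\end{document}
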